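\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\theoremstyle{remark}
\newtheorem{para}{\bf}[subsection]
\newtheorem{rmk}[para]{\bf Remark}
\theoremstyle{definition}
\newtheorem{exam}[para]{\bf Example}
\newtheorem{dfn}[para]{\bf Definition}
\theoremstyle{plain}
\newtheorem{thm}[para]{\bf Theorem}
\newtheorem{lemma}[para]{\bf Lemma}
\newtheorem{cor}[para]{\bf Corollary}
\newtheorem{prop}[para]{\bf Proposition}

\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fj}{{\mathfrak j}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\bn}{{\bar{\mathfrak n}}}
\newcommand{\bp}{{\bar{\mathfrak p}}}
\newcommand{\bN}{{\bar N}}
\newcommand{\bP}{{\bar P}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cI}{{\mathcal I}}
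\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\DBZ}{{\mathbb D}_{\rm BZ}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\RHom}{{\rm RHom}}
\newcommand{\uRHom}{{\rm R}\underline{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\ind}{{\rm ind}}
\newcommand{\Rep}{{\rm Rep}}
\newcommand{\Pol}{{\rm Pol}}
\newcommand{\alg}{{\rm alg}}

\begin{document}

\title[Second adjointness for locally analytic representations]{Second adjointness for the functors $\cF^G_P$ and for locally analytic parabolic induction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a connected reductive $p$-adic group $G$ we prove a locally analytic version of Bernstein's second adjointness theorem, in all cohomological degrees. It describes the Ext-groups from an Orlik--Strauch representation to any locally analytic representation of compact type, and from a parabolically induced representation to any admissible one. We deduce the conjecture of Strauch and Wu on Bernstein--Zelevinsky duality, and we extend Emerton's adjunction formula to all admissible representations.
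\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is concerned with the locally analytic counterpart of Bernstein's second adjointness theorem. Let $G$ be the group of $F$-points of a connected reductive group over a finite extension $F$ of $\Q_p$, and let $P=LN$ and $\bP=L\bN$ be opposite proper parabolic subgroups. For smooth representations the Jacquet functor along $N$ is left adjoint to induction from $P$ and, up to a twist, right adjoint to induction from $\bP$ \cite{Be}. In \cite{Or} Orlik used Jacquet functors to study the functors $\cF^G_P$ of \cite{OS}. He computed Ext-groups inside small categories built from their images, and he found a formula of Bernstein's type for homomorphisms out of certain principal series.

\vskip8pt

The general adjunction formulas known so far are due to Emerton \cite[Thm.~0.13]{Em2} and Breuil \cite[Prop.~4.2]{Br}, see also \cite{BC}. They describe homomorphisms only, and they require the target to be very strongly admissible. Higher Jacquet modules were constructed by Lee \cite{Le}. Strauch and Wu \cite[Rem.~1.7]{SW} proposed to look for a derived form of Breuil's formula, and Li, Su and Wu \cite[Rem.~1.5]{LSW} recently noted that it is still missing. Our first result supplies it.

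Below, Ext-groups are taken in the category of solid modules over the distribution algebra. For admissible representations they are the usual Ext-groups of the dual $D(G)$-modules. The category $\Rep^z(L)$ is defined in \ref{lattices}. It contains all admissible representations of $L$ and all representations of compact type with a central character. We write $M^\vee$ for the space of $\fn$-nilpotent vectors in the dual of $M$, and $C_c^{\rm lp}$ for compactly supported locally polynomial functions.

\vskip8pt

{\bf Theorem 1.} {\it Let $\Pi$ be a locally analytic $G$-representation of compact type and let $i\ge 0$.

a) For every $M\in\cO^{\bp}_\alg$ and every smooth admissible $L$-representation $V$, restriction to the open cell is a bijection
$$\Ext^i_G(\cF^G_{\bP}(M,V),\Pi)\longrightarrow \Ext^i_{(\fg,P)}(M^\vee\otimes C_c^\infty(N,V),\Pi).$$

b) Let $\sigma\in\Rep^z(L)$ be of compact type. Suppose that $\Pi$ is admissible, or that $\sigma$ has an infinitesimal character whose parameter consists of algebraic numbers. Then restriction is a bijection
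$$\Ext^i_G(\Ind^G_{\bP}(\sigma),\Pi)\longrightarrow \Ext^i_{(\fg,P)}(C_c^{\rm lp}(N,\sigma),\Pi).$$}

The assumption in b) cannot simply be dropped, even for ${\rm SL}_2(\Q_p)$, see Example \ref{liouville}. There is however a modified induction $\Ind^!_{\bP}$ for which Bernstein's theorem holds with no condition on the weights or on the target. It is related to $\Ind^G_{\bP}$ as a Verma module is to a dual Verma module. Let $r_P(\Pi)=D(L)\otimes^{\mathbb L}_{D(P)}\Pi$ be the derived functor of $N$-coinvariants. Put $d=\dim N$ and $\eta=\delta_P\cdot\det\fn$, where $\delta_P=|\det\fn|_F$.

\vskip8pt

{\bf Theorem 2.} {\it There is an exact functor $\Ind^!_{\bP}$ from $\Rep^z(L)$ to locally analytic $G$-representations such that, naturally in $\sigma$ and $\Pi$,
$$\RHom_G(\Ind^!_{\bP}(\sigma),\Pi)\cong \RHom_L(\sigma\otimes\eta,\,r_P(\Pi))[-d].$$
If $W$ is a finite-dimensional algebraic and $V$ a smooth admissible $L$-representation, then $\Ind^!_{\bP}(W\otimes V)=\cF^G_{\bP}((U(\fg)\otimes_{U(\fp)}W)^\vee,V)$.}

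\vskip8pt

As an application we determine the Bernstein--Zelevinsky dual $\DBZ=\uRHom_G(-,C^{an}_c(G))$ of Orlik--Strauch representations. We write $\DBZ^\infty$ for its smooth analogue on $L$. The following is Conjecture 1.5 of \cite{SW}, where it is proved when $P$ is a Borel subgroup and $V$ is a character.

\vskip8pt

{\bf Theorem 3.} {\it For $M\in\cO^{\bp}_\alg$ and a smooth $L$-representation $V$ of finite length,
$$\DBZ(\cF^G_{\bP}(M,V))\cong \cF^G_P(M^\vee,\DBZ^\infty(V)).$$}

Finally we remove the hypothesis of very strong admissibility from Emerton's theorem. Here $J_P$, $I^G_{\bP}$ and balanced maps are as in \cite{Em2}, and are recalled in \ref{emerton}.

\vskip8pt

{\bf Theorem 4.} {\it Let $F=\Q_p$ and let $\sigma$ and $\Pi$ be admissible. Then
$$\Hom_G(I^G_{\bP}(\sigma),\Pi)=\Hom_L(\sigma\otimes\delta_P,J_P(\Pi))^{\rm bal}.$$
If $G$ is quasi-split with Borel subgroup $B$, then an absolutely irreducible admissible $\Pi$ with $J_B(\Pi)\neq0$ is, after a finite extension of scalars, a subquotient of a principal series.}

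\vskip8pt

The proofs start from a two-term presentation by compactly induced representations. It is a variant, for arbitrary $P$, of the Koszul resolution of Kohlhaase and Schraen \cite{KS}. Jacquet's lemma then reduces the problem to comparing Lie algebra cohomology with and without a growth condition. For algebraic weights we use the homotopy underlying the theorem of Casselman and Osborne \cite{CO} and estimate its denominators. A related comparison of completions of a dual Verma module is proved in \cite[Prop.~1.10]{SW} by means of $\cD$-modules, following \cite{BB}. For an admissible target the denominators are not controlled. In that case we resolve by Verma modules and discard those of large slope. The finite-dimensionality of Ext-groups from a principal series to an admissible representation is proved in \cite[Thm.~1.4]{LSW}; we do not use it.

\vskip8pt

{\it Notation and conventions.} The coefficient field $K$ is a finite extension of $F$, and locally analytic means locally $F$-analytic. Gothic letters denote Lie algebras. Enveloping algebras $U(\fg)$, their centres $Z(\fg)$ and distribution algebras $D(G)$ have coefficients in $K$. For compact $H$ we write $D(H)=\varprojlim D_r(H)$ as in \cite{ST1}. These are noetherian Banach algebras, flat over $D(H)$. A prime denotes the continuous dual and $\cL$ denotes continuous linear maps. Induction is not normalized, and induced functions satisfy $f(gq)=q^{-1}f(g)$. The group $G$ need not be split. The category $\cO^{\bp}_\alg$ consists of the finitely generated $U(\fg)$-modules with a compatible algebraic action of $\bP$ over $K$. For split groups it is the category of \cite{OS}.

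\section{A review of locally analytic representations and their Ext-groups}

In this section $G$ may be any second countable locally analytic group.

\subsection{The category $\Rep(G)$}

We use solid $K$-vector spaces as an ambient abelian category, see \cite[\S3]{RR1} and \cite{RR2}. A {\it Smith space} is a space $S=S^\circ[1/p]$ with $S^\circ$ a profinite torsion-free $O_K$-module. Smith spaces are compact projective generators. They are flat and stable under tensor products, and $S\mapsto S'$ is an exact anti-equivalence with Banach spaces. The morphisms between two Smith spaces form a Banach space for the operator norm.

An {\it LS-space} is the union of an increasing sequence of Smith spaces. Spaces of compact type are examples. For an LS-space $V$ the Mittag-Leffler theorem gives $\RHom_K(V,K)=V'$. If a profinite module is a countable union of closed submodules, then one of them is open, by Baire's theorem. Hence surjections of LS-spaces lift compact submodules, and {\it a complex of LS-spaces is exact as soon as the underlying complex of vector spaces is exact}. We use this without further mention.

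An action of a compact group $H$ on a Smith space $S$ is {\it analytic} if $H\to{\rm End}(S)$ is locally analytic for the operator norm. Equivalently, $S'$ is a Banach module over some $D_r(H)$. We let $\Rep(G)$ be the category of LS-spaces with an action of $G$ which are unions of sequences of analytic Smith representations of a compact open subgroup. It contains all locally analytic representations of compact type. Its objects are modules over the solid Hopf algebra $D(G)$, and $\Ext_G$ and $\RHom_G$ refer to the category of all solid $D(G)$-modules. For a closed Lie subgroup $J$ we define $\Ext_{(\fg,J)}$ in the same way, using the ring $D(\fg,J)=U(\fg)\otimes_{U(\fj)}D(J)$. We define $\Ext_\fg$ using $U(\fg)$. Compact induction from an open subgroup is denoted by $\ind$, and its elements are sums of symbols $[g,a]$. It satisfies Shapiro's lemma.

\subsection{Compact groups}

By \cite[Prop.~3.1]{ST2} the Chevalley--Eilenberg complex $D(J)\otimes\bigwedge^\bullet\fj$ resolves the algebra $D^\infty(J)=D(J)/\fj D(J)$ of smooth distributions. For compact $J$ let $e_J\in D^\infty(J)$ be the normalized Haar measure.

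\begin{lemma}\label{compact}
Let $J$ be compact, and let $A,\Pi$ be solid $D(\fg,J)$-modules with $A$ a direct sum of Smith spaces. Put $X=\Ext^q_\fg(A,\Pi)=H^q(\fg,\Hom_K(A,\Pi))$.

i) Restriction identifies $\Ext^q_{(\fg,J)}(A,\Pi)$ with $e_JX$.

ii) If $J$ is open, $A$ is an analytic Smith representation and $\Pi\in\Rep(J)$, then $X$ is a smooth representation of $J$ and $\Ext^q_J(A,\Pi)=X^J$.
\end{lemma}

\begin{proof}
i) Put $R=D(\fg,J)$. The complex $R\otimes\bigwedge^\bullet\fg$ resolves $D^\infty(J)$. Tensor it with $A$ and untwist the diagonal action by the Hopf algebra structure. We get a projective resolution which shows that $R\otimes^{\mathbb L}_{U(\fg)}A=D^\infty(J)\otimes A$. Hence $X=\Ext^q_R(D^\infty(J)\otimes A,\Pi)$. Right multiplication on $D^\infty(J)$ induces the natural action on $X$, and $A$ is the direct summand cut out by $e_J$.

ii) A cocycle $c$ takes values in the Banach space $\Hom_K(A,S)$ for some analytic Smith subrepresentation $S\subset\Pi$. For small $x\in\fg$ Cartan's formula gives
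$$\exp(x)c-c=d\Big(\sum_{i\ge1}x^{i-1}\iota_xc/i!\Big).$$
The sum is an analytic function of $x$. Integrating, we see that $D(J')$ acts on the class of $c$ through its augmentation, for some open subgroup $J'$.
\end{proof}

\subsection{Admissible representations}

The functor $\RHom_K(-,K)$ takes solid $D(G)$-modules to complexes of abstract $D(G)$-modules. It gives the map in the next statement, whose target is the group used for instance in \cite{BQ}.

\begin{lemma}\label{abstract}
If $V,\Pi\in\Rep(G)$ and $\Pi$ is admissible, then $\Ext^q_G(V,\Pi)\to\Ext^q_{D(G)}(\Pi',V')$ is bijective for all $q$.
\end{lemma}

\begin{proof}
Let $H$ be compact open. We resolve $V$ by $K[(G/H)^{\bullet+1}]\otimes V$, apply Shapiro's lemma and pass to unions. This reduces us to the case where $G=H$ and $V=A$ is an analytic Smith representation. Put $Y=A'$, $X=\Pi'$ and $X_s=D_s(H)\otimes_{D(H)}X$. Then $\Hom_K(A,\Pi)=\varinjlim_s\cL(X_s,Y)$. For $s$ close to $1$ flatness gives $\Ext^q_{D(H)}(X,Y)=\Ext^q_{D_s(H)}(X_s,Y)$. As $X_s$ is finitely generated, this proves the claim for $q=0$. Both sides are $\delta$-functors of $Y$. By dimension shifting it suffices to show, on each side, that a class of degree $q>0$ is killed by a closed embedding of $Y$ into another Banach module.

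On the right, take a resolution $P_\bullet$ of $X_s$ by finite free modules. A cocycle is a continuous map to $Y$ from a closed submodule of $P_{q-1}$. Closed subspaces of Banach spaces over $K$ are complemented, so it extends to a continuous linear map $c:P_{q-1}\to Y$. Then $v\mapsto(\delta\mapsto c(\delta v))$ shows that the class dies in the module $\cL(D_s(H),Y)$.

On the left, by Lemma \ref{compact} it suffices to kill a class in $H^q(\fg,B)$, where $B=\cL(X_s,Y)$. By the Poincar\'e lemma $H^q(\fg,C^{an}(H,B))=0$, also for the diagonal action. So the class dies in $C\hat\otimes B$ for some Banach subrepresentation $C\subset C^{an}(H,K)$ containing the constants. It is therefore killed by $Y\to C\hat\otimes Y$.
\end{proof}

\section{Induction with growth conditions}

\subsection{Lattices and graded modules}\label{lattices}

Fix a cocharacter $\mu$ over $F$ with centralizer $L$ and with positive weights on $\fn$. Put $t=\mu(p)$ and $z=-d\mu(1)$. We grade $\fg$ by the eigenvalues of ${\rm ad}(z)$. Thus $\bn=\fg_{>0}$, $\fl=\fg_0$, $\fn=\fg_{<0}$, and ${\rm Ad}(t)=p^{-j}$ on $\fg_j$.

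Fix a small graded $O_F$-Lie lattice $\fh_0\subset\fg$ and put $\fh_m=p^m\fh_0$. The groups $H=H_m=\exp(p^2\fh_m)$ have Iwahori decompositions $H=H_NH_LH_{\bN}=H_{\bN}H_LH_N$, where a subscript $N$, $L$, $\bN$ or $P$ denotes the intersection with that subgroup. The groups $t^kH_Nt^{-k}$ decrease to $1$, and the groups $t^kH_{\bN}t^{-k}$ increase to $\bN$. Put $L_0=H_0\cap L$.

We let $\Rep^z(L)$ consist of those $\sigma\in\Rep(L)$ which are the union of an increasing sequence of compact $L_0$-stable submodules $C_j$ such that $C_j[1/p]$ is analytic and stable under $t^{\pm1}$. This is a version of the condition used in \cite{Em1}. It holds if $t$ acts by a scalar. It also holds if $\sigma$ is admissible, since $t^{\pm1}$ act on each $D_r(L_0)\otimes_{D(L_0)}\sigma'$.

\begin{dfn}
A {\it lattice of level $m$} is a graded module $\Lambda=\bigoplus_{n\ge0}\Lambda_n$, with each $\Lambda_n$ a profinite torsion-free $O_K$-module, together with

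a) a continuous graded action of $\fh_m$;

b) a continuous automorphism $\theta$ of $\Lambda[1/p]$ of degree zero which commutes with $\fh_m$ and satisfies $p^m\theta^{\pm1}\Lambda\subset\Lambda$.

We let $t$ act in degree $n$ by $p^{-n}\theta$, and we put
$$M_\Lambda=\Lambda[1/p],\qquad A_\Lambda=\Big(\prod_n\Lambda_n\Big)[1/p],\qquad E_\Lambda=\bigcup_{k\ge0}t^kA_\Lambda .$$
\end{dfn}

A lattice of level $m$ is also one of any larger level. The group $H=H_m$ acts analytically on the Smith space $A_\Lambda$ by the exponential series. We have $t^kA_\Lambda=(\prod p^{-kn}\Lambda_n)[1/p]$ for $k\in\Z$, so $t^{-1}A_\Lambda\subset A_\Lambda$. The space $M_\Lambda$ is stable under $\fg$, $t^\Z$, $H_L$ and $N$. The space $E_\Lambda$ of series of exponential growth is stable under $\fg$, $t^\Z$, $H_L$ and $\bN$.

\begin{dfn}
A {\it graded module} is a $(\fg,L)$-module $\cM=\bigoplus_{n\ge0}\cM_n$ with $\cM_n\in\Rep(L)$, on which $\fg$ acts by continuous graded maps. A {\it growth condition} on $\cM$ is an increasing sequence of $L_0$-stable lattices $\Lambda^j\subset\cM$ with union $\cM$ such that
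$$\cM^\dagger:=\bigcup_jE_{\Lambda^j}\subset\prod_n\cM_n$$
is stable under $L$. The inclusions $\Lambda^j\subset\cM$ are required to be continuous and compatible with the grading, with $\fg$, with $t$, and with the group $H_L$ belonging to the level of $\Lambda^j$.
\end{dfn}

Then $\cM$ is a $(\fg,P)$-module and $\cM^\dagger$ is a $(\fg,\bP)$-module. Let $(M,E)$ be one of the pairs $(\cM,\cM^\dagger)$ or $(M_\Lambda,E_\Lambda)$, and let $\Gamma\subset L$ be an open subgroup acting on it. We let $\cI_\Gamma(E)$ be the space of functions $f:G\to E$ such that

\begin{enumerate}
\item $f(gq)=q^{-1}f(g)$ for all $q\in\Gamma\bN$;
\item for each $g$ we have $f(g\exp x)=e^{-x}f(g)$ for all sufficiently small $x\in\fg$;
\item the support of $f$ is compact modulo $\Gamma\bN$.
\end{enumerate}

\noindent The group $G$ acts by left translation. We let $\cJ_\Gamma(M)$ be the subspace of those $f$ which are supported in $P\bN$ and satisfy $f(P)\subset M$. We abbreviate
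$$\cI(\cM)=\cI_L(\cM^\dagger),\qquad \cJ(\cM)=\cJ_L(\cM).$$
The map $f\mapsto(u\mapsto uf(u))$ identifies $\cJ(\cM)$ with $C_c^\infty(N)\otimes\cM$. Here $P$ acts diagonally and $\fg$ acts on the second factor.

Let $\Lambda$ be one of the lattices in question, with its level so large that $H_L\subset\Gamma$. For $a\in A_\Lambda$ let $f_a\in\cI_\Gamma(E)$ be the function supported on $H\Gamma\bN$ with $f_a(hq)=q^{-1}h^{-1}a$. Suppose that $t\in\Gamma$. For $u\in H_N$ and $k\ge0$ the restriction of $f_a$ to $u(t^kH_Nt^{-k})\Gamma\bN$ is $ut^kf_{t^{-k}u^{-1}a}$. Moreover, if $a=t^{-k}f(g)$ lies in $A_\Lambda$, then $f$ agrees near $g$ with $gt^kf_a$. Hence $\cI_\Gamma(E)$ is the sum of the countably many Smith spaces $gf_{A_\Lambda}$. This makes it an object of $\Rep(G)$. In the same way $\cJ_\Gamma(M)$ is spanned by the $gf_a$ with $g\in P$ and $a\in M_\Lambda$. It is an LS-space and a $D(\fg,P)$-module.

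\subsection{Examples}

Let $\sigma=\bigcup C_j$ be in $\Rep^z(L)$. Put $\fn_0=\fh_0\cap\fn$ and $\bn_0=\fh_0\cap\bn$.

\begin{exam}\label{exind}
Let $\Pol(N,\sigma)=\bigoplus_n\Hom(U(\fn)_{-n},\sigma)$ be the space of polynomial functions on $N$ with values in $\sigma$. It is a graded submodule of $\Hom_{U(\bp)}(U(\fg),\sigma)$. The modules $\Lambda^j=\bigoplus_n\Hom(U(\fn_0)_{-n},C_j)$ are lattices, because $U(\fn_0)\fh_0\subset\fh_0U(\fn_0)$. They form a growth condition. Indeed $\cM^\dagger$ consists of the maps which send $U(\fh_m)$ into a compact set for some $m$, that is, of the convergent Taylor series. If $\sigma$ is of compact type, Taylor expansion therefore gives
$$\cI(\cM)=\Ind^G_{\bP}(\sigma),\qquad\cJ(\cM)=C_c^{\rm lp}(N,\sigma).$$
\end{exam}

\begin{exam}\label{exOS}
Let $M\in\cO^{\bp}_\alg$ and let $V$ be a smooth admissible $L$-representation. Choose a finite-dimensional $\bP$-submodule $W$ which generates $M$. The representation of \cite{OS} consists of the elements of $\Ind^G_{\bP}(W'\otimes V)$ killed by the kernel of $U(\fg)\otimes_{U(\bp)}W\to M$. In other words
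$$\cF^G_{\bP}(M,V)=\Hom_{(\fg,\bP)}(M,C^{an}(G,V)),$$
where $\fg$ and $\bP$ act by right translation and $\bP$ also acts on $V$. This formula makes sense for any smooth $V$ of countable dimension.

Grade $M$ by $z$. Up to a shift of the grading, $\cM=M^\vee\otimes V$ is a graded module with $\prod\cM_n=\Hom(M,V)$. Let $W^\circ\subset W$ be a graded $L_0$-stable lattice, and put $M^\circ=U(\fh_m)W^\circ$ with $m$ large. The lattices $\bigoplus_n\Hom(M^\circ_{-n},C_j)$, for $V=\bigcup C_j$, form a growth condition. Again $\cM^\dagger$ consists of the maps which send $U(\fh_{m'})W^\circ$ into a compact set for some $m'$. Sending $y\in\cF^G_{\bP}(M,V)$ to $g\mapsto(v\mapsto y(v)(g))$, we get
$$\cI(\cM)=\cF^G_{\bP}(M,V),\qquad\cJ(\cM)=M^\vee\otimes C_c^\infty(N,V).$$
\end{exam}

\begin{exam}\label{exverma}
Let $M(\sigma)=U(\fg)\otimes_{U(\fp)}\sigma=U(\bn)\otimes\sigma$. The modules $U(\bn_0)\otimes C_j$ are lattices, because $\fh_0U(\bn_0)\subset U(\bn_0)\fh_0$. The space $M(\sigma)^\dagger$ does not change if $\bn_0$ is replaced by another graded Lie lattice in $\bn$, so it is stable under $L$. We define
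$$\Ind^!_{\bP}(\sigma)=\cI(M(\sigma)).$$
The functor $\sigma\mapsto M(\sigma)^\dagger$ is exact, since surjections lift compact submodules. As $\cI(\cM)$ is the space of sections of a sheaf on the profinite set $G/\bP$ with stalks $\cM^\dagger$, the functor $\Ind^!_{\bP}$ is exact. The canonical map $M(\sigma)\to\Pol(N,\sigma)$ induces $\Ind^!_{\bP}(\sigma)\to\Ind^G_{\bP}(\sigma)$.
\end{exam}

\subsection{A presentation}

Let $\Lambda$ be a lattice of level $m$. Put $H=H_m$, $\Gamma=H_Lt^\Z$, $A=A_\Lambda$ and $M=M_\Lambda$. We write $\cI(\Lambda)=\cI_\Gamma(E_\Lambda)$ and $\cJ(\Lambda)=\cJ_\Gamma(M)$. We have $H/(H\cap tHt^{-1})=H_N/tH_Nt^{-1}$, and $t^{-1}ha=(t^{-1}ht)t^{-1}a$ for $h\in H\cap tHt^{-1}$ and $a\in A$. So there is an endomorphism $\cU$ of $\ind_H^GA$ whose powers are
$$\cU^k[g,a]=\sum_{u\in H_N/t^kH_Nt^{-k}}[gut^k,\,t^{-k}u^{-1}a].$$
It preserves $\ind_{H_P}^PM$.

\begin{prop}\label{presentation}
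The map $[g,a]\mapsto gf_a$ gives compatible exact sequences
$$0\to\ind_H^GA\xrightarrow{\ \cU-1\ }\ind_H^GA\to\cI(\Lambda)\to0,$$
$$0\to\ind_{H_P}^PM\xrightarrow{\ \cU-1\ }\ind_{H_P}^PM\to\cJ(\Lambda)\to0.$$
In particular $\cI(\Lambda)$ and $\cJ(\Lambda)$ are exact functors of $\Lambda$.
\end{prop}

\begin{proof}
Put $\cI_0=\cI_{H_L}(E_\Lambda)$ and $(Tf)(g)=t^{-1}f(gt^{-1})$. The map $G/H_L\bN\to G/\Gamma\bN$ is a covering with group $t^\Z$ and has a continuous section. Hence
$$0\to\cI_0\xrightarrow{T-1}\cI_0\xrightarrow{\sum_{k\in\Z} T^k}\cI(\Lambda)\to0$$
is exact. Define $\pi:\ind_H^GA\to\cI_0$ by $[g,a]\mapsto gf_a$, with $f_a$ now formed for the group $H_L$. Let $f_{a,u,k}$ be the restriction of $f_a$ to $u(t^kH_Nt^{-k})H_L\bN$. A direct computation gives
$$T^kf_{a,u,k}=\pi[ut^k,\,t^{-k}u^{-1}a].$$
In particular $\pi\cU=T\pi$. It suffices to show that $T$ is locally nilpotent on the cokernel of $\pi$ and that $\cU$ is locally nilpotent on its kernel. For then $T-1$ and $\cU-1$ are bijective there.

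Let $f\in\cI_0$ and $g\in G$. For large $k$ the element $a=(T^kf)(gt^k)=t^{-k}f(g)$ lies in $A$, and $T^kf$ agrees near $gt^k$ with $gt^kf_a$. By compactness and the displayed formula, a power of $T$ carries $f$ into the image of $\pi$.

Now let $x\in\ind_H^GA$. There is a compact set $\Omega\subset G$ such that each $\cU^kx$ is a sum of terms $[gt^k,a]$ with $g\in\Omega$. The image of such a term under $\pi$ is supported on $gt^kH\bN$. Suppose that $gt^kH\bN$ meets $g't^kH\bN$, with $g,g'\in\Omega$. Then $g^{-1}g'=u_1l\bar nu_2$ with $u_1,u_2\in t^kH_Nt^{-k}\subset H$, $l\in H_L$ and $\bar n\in\bN$. So $\bar n$ lies in the compact set $\bN\cap H\Omega^{-1}\Omega H$, which is contained in $t^kH_{\bN}t^{-k}$ for large $k$. For such $k$ we get $gt^kH=g't^kH$. Thus the terms of $\cU^kx$ belonging to different cosets have images with disjoint supports. Since $\pi$ is injective on each $[g,A]$, the equation $\pi x=0$ implies $\cU^kx=0$.

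The same argument with $g\in P$ and $a\in M$ gives the second sequence.
\end{proof}

\section{Are the Ext-groups determined by the open cell?}

\subsection{The main theorem}\label{main}

We say that a graded module $\cM$ has {\it algebraic exponents} if two conditions hold. First, $Z(\fg)$ acts through a finite-dimensional quotient whose characters have Harish-Chandra parameters taking values in $\overline\Q$ on cocharacters. Second, the operator $\zeta$ given by $z-n$ on $\cM_n$ is killed by a non-zero polynomial with rational coefficients.

\begin{thm}\label{mainthm}
Let $\cM$ be a graded module with a growth condition and let $\Pi\in\Rep(G)$. The restriction map
$$\RHom_G(\cI(\cM),\Pi)\longrightarrow\RHom_{(\fg,P)}(C_c^\infty(N)\otimes\cM,\Pi)$$
is an isomorphism in each of the following cases:

a) $\Pi$ is admissible;

b) $\cM=M(\sigma)$ as in Example \ref{exverma};

c) $\cM$ has algebraic exponents.
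\end{thm}

The module of Example \ref{exOS} has algebraic exponents. So does that of Example \ref{exind} if $\sigma$ has an infinitesimal character with algebraic parameter. Theorem 1 is therefore a special case.

\vskip8pt

Fix $\Pi$. Consider pairs consisting of a $D(G)$-module $\cI$ and a $D(\fg,P)$-linear map $\cJ\to\cI$. Call a pair {\it good} if $\RHom_G(\cI,\Pi)\to\RHom_{(\fg,P)}(\cJ,\Pi)$ is an isomorphism. This property passes to direct sums, to direct summands, and from two terms of a short exact sequence to the third. Hence it passes to countable increasing unions. It also passes from the terms of a left resolution to the pair being resolved. Call a lattice $\Lambda$ of a given level {\it good} if $\cJ(\Lambda)\to\cI(\Lambda)$ is good.

\begin{lemma}\label{reduction}
If the lattices $\Lambda^j$ of the growth condition are good at all large levels, then $\cJ(\cM)\to\cI(\cM)$ is good.
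\end{lemma}

\begin{proof}
The permutation representations $S_q=K[(L/L_0t^\Z)^{q+1}]$ resolve the trivial representation of $L$. Give $S_q\otimes\cM$ the growth condition with $(S_q\otimes\cM)^\dagger=S_q\otimes\cM^\dagger$. Partition $G/\bP$ into finitely many translates of compact open subsets of $N$. This identifies the vector space $\cI(S_q\otimes\cM)$ with $S_q\otimes\cI(\cM)$, compatibly with the differentials. So $\cI(S_\bullet\otimes\cM)$ resolves $\cI(\cM)$, and likewise for $\cJ$.

Since $t$ is central in $L$, each $S_q$ is a direct sum of representations $K[L/\Gamma]$ with $\Gamma=L't^\Z$ and $L'\subset L_0$ open. Taking the coefficient of the base point gives
$$\cI(K[L/\Gamma]\otimes\cM)=\cI_\Gamma(\cM^\dagger)=\bigcup_j\cI_\Gamma(E_{\Lambda^j}).$$
Choose the level of $\Lambda^j$ so large that $H_L\subset L'$. Averaging over $L'/H_L$ exhibits $\cI_\Gamma(E_{\Lambda^j})$ as a direct summand of $\cI(\Lambda^j)$. All of this is compatible with $\cJ$.
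\end{proof}

\subsection{Tame lattices}

For a lattice $\Lambda$ consider the complex $\bigwedge^\bullet\bn\otimes M_\Lambda$ which computes $\bn$-homology. It is the direct sum of its parts $C_{\bullet,n}$ of total degree $n$. We measure operators on it by means of $\bigwedge^\bullet\bn_0\otimes\Lambda$. Another lattice in $\bn$ changes the norms only by a bounded factor.

\begin{dfn}
The lattice $\Lambda$ is {\it tame} if there are constants $k,R$ and, for $n>k$, continuous contracting homotopies $h_n$ of $C_{\bullet,n}$ such that the numbers $\beta_n=\max(1,\|h_n\|)$ satisfy $\prod_{k<i\le n}\beta_i\le R^n$.
\end{dfn}

\begin{lemma}\label{tameex}
i) Let $\fu\subset\bn$ be a graded Lie lattice. If $\Lambda=U(\fu)\otimes W$ as a graded $\fu$-module, with $W$ concentrated in finitely many degrees, then $\Lambda$ is tame.

ii) A lattice in a graded module with algebraic exponents is tame.
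\end{lemma}

\begin{proof}
i) In each positive degree $\bigwedge^\bullet\fu\otimes U(\fu)$ is a bounded exact complex of finite free modules. So it is contractible integrally, and the $\beta_n$ are bounded.

ii) We first argue as in \cite{CO}. The complex $\bigwedge^\bullet\bn\otimes U(\fg)$ is a free resolution of the right module $U(\fg)/\bn U(\fg)$. It carries commuting actions of $Z(\fg)$ and of $z$, the latter diagonal. By Harish-Chandra's theorem there is a monic polynomial $B\in Z(\fg)[X]$ with $B(z)\in\bn U(\fg)$. Its roots at an infinitesimal character $\lambda$ are the numbers $\langle w\lambda,z\rangle+c$, where $w$ runs through the Weyl group and $c\in\Q$ is fixed. Thus $B(z)$ acts on the resolution as $\partial s+s\partial$, for a matrix $s$ over $U(\fg)$ which we may take of degree zero.

Now tensor with $M_\Lambda$. The ring $Z(\fg)[X,Y]$ acts on the resulting complex by $X=z$ and $Y=\zeta$, and $X-Y$ acts on $C_{\bullet,n}$ as $n$. Divide this ring by $B(X)$, by the annihilator of $\cM$ in $Z(\fg)$ and by the given polynomial in $Y$. The quotient is finite-dimensional, and the eigenvalues of $X-Y$ on it are algebraic numbers. So $X-Y$ is killed there by some non-zero $b\in\Z[T]$. It follows that $b(n)=\partial s'+s'\partial$ on $C_{\bullet,n}$, where $s'$ is a fixed matrix over $U(\fg)[\zeta]$. Its norm is bounded independently of $n$.

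Choose $k$ with $b(n)\neq0$ for $n>k$, and put $h_n=s'/b(n)$. It remains to show that $\sum_{k<i\le n}v_p(b(i))=O(n)$. Let $\alpha$ be a root of $b$, and let $i_0\in(k,n]$ maximize $v_p(i-\alpha)$. For $i\ne i_0$ we have $v_p(i-\alpha)\le v_p(i-i_0)$, and these terms add up to at most $v_p(n!)\le n$. Finally $v_p(i_0-\alpha)\le v_p(b(i_0))+O(1)=O(\log n)$, because $b(i_0)$ is a non-zero integer of polynomial size.
\end{proof}

Let $A=A_\Lambda$ and $M=M_\Lambda$. Since $t^{-1}$ preserves $A$, the element $t$ acts on $\Hom_K(A,\Pi)$ by $c\mapsto tct^{-1}$, and hence on $\Ext^q_\fg(A,\Pi)$. It acts bijectively on $\Ext^q_\fg(M,\Pi)$.

\begin{prop}\label{growth}
If $\Lambda$ is tame, then $\varinjlim_t\Ext^q_\fg(A,\Pi)\to\Ext^q_\fg(M,\Pi)$ is bijective for all $q$.
\end{prop}

\begin{proof}
Put $Q=\Hom_K(M,\Pi)=\prod_n\Hom_K(M_n,\Pi)$. The colimit of $\Hom_K(A,\Pi)$ along $t$ is the submodule $Q^{\exp}=\bigcup_j\Hom_K(t^{-j}A,\Pi)$ of $Q$. It consists of the families $(c_n)$ which take values in one analytic Smith subspace $S\subset\Pi$ and satisfy $\|c_n\|\le R^{n+1}$ for some $R$. We have to show that $H^\bullet(\fg,Q/Q^{\exp})=0$. The Hochschild--Serre spectral sequence of the subalgebra $\bn$ reduces this to $H^\bullet(\bn,Q/Q^{\exp})=0$, since $\bn$ acts nilpotently on $\bigwedge^\bullet(\fg/\bn)$.

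The $\bn$-cochain complex of $Q$ is $\prod_n\Hom_K(C_{\bullet,n},\Pi)$. Its differential is $d_0+d_1$. Here $d_0$ is the transpose of $\partial$ and preserves $n$, while $d_1$ comes from the action of $\bn$ on $\Pi$ and strictly increases $n$. The factors with $n>k$ form a subcomplex, and the quotient is the same for $Q$ and $Q^{\exp}$. So it suffices to show that the two subcomplexes are acyclic.

Let $h$ be the transpose of $(h_n)_{n>k}$. It preserves exponential growth. We have
$$dh+hd=1+\epsilon,\qquad\epsilon=d_1h+hd_1,$$
and $\epsilon$ strictly increases $n$. Hence $1+\epsilon$ is bijective on the full product. Suppose that $(1+\epsilon)c'=c$, where $c$ takes values in $S$ and $\|c_n\|\le R^{n+1}$. We may assume that $R\ge1$ and that $R$ bounds the norm of $d_1$ on $S$-valued cochains. Then $c'$ takes values in $S$, and
$$\|c'_n\|\le\max\Big(\|c_n\|,\ R\beta_n\max_{k<i<n}\beta_i\|c'_i\|\Big).$$
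By induction $\|c'_n\|\le R^{n+1}\beta_n\prod_{k<i<n}\beta_i^2$. By tameness $c'$ has exponential growth. Thus $1+\epsilon$ is a null-homotopic automorphism of both subcomplexes, and they are acyclic.
\end{proof}

\begin{prop}\label{tamegood}
A tame lattice is good, for every $\Pi\in\Rep(G)$.
\end{prop}

\begin{proof}
Put $X=\Ext^q_\fg(A,\Pi)$ and $Y=\Ext^q_\fg(M,\Pi)$. By Lemma \ref{compact} and Shapiro's lemma,
$$\Ext^q_G(\ind_H^GA,\Pi)=X^H,\qquad\Ext^q_{(\fg,P)}(\ind_{H_P}^PM,\Pi)=e_{H_P}Y.$$
The restriction to $\fg$ of a class on the left is invariant under conjugation by $G$, resp.\ $P$. Hence on both spaces $\cU$ acts by
$$\cU^kx=\sum_{u\in H_N/t^kH_Nt^{-k}}u\,t^kx .$$
By Proposition \ref{presentation} it suffices to show that $\cU$ is locally nilpotent on the kernel and the cokernel of $X^H\to e_{H_P}Y$.

An element $x$ of the kernel is killed by some $t^k$, by Proposition \ref{growth}. So $\cU^kx=0$.

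Let $y\in e_{H_P}Y$. By Proposition \ref{growth} some $t^ky$ is the image of an element $x\in X$. This element is fixed by an open subgroup of $H$, by Lemma \ref{compact}. Now we follow the proof of Jacquet's lemma. For $h\in H_{\bN}$ we have $ht^jx=t^j(t^{-j}ht^j)x$. So after increasing $k$ we may assume that $x$ is fixed by $H_{\bN}$. Since $H=H_PH_{\bN}$, the average of $x$ over $H_P$ then lies in $X^H$. Its image in $Y$ is $[H_N:t^kH_Nt^{-k}]^{-1}\cU^ky$.
\end{proof}

Together with Lemmas \ref{reduction} and \ref{tameex}, this proves cases b) and c) of Theorem \ref{mainthm}.

\begin{rmk}\label{internal}
In these two cases the theorem also holds for the internal functor $\uRHom$. To see this we must tensor all pairs with a Smith space $S$. That operation is exact and commutes with colimits. It turns $A_\Lambda$ and $M_\Lambda$ into the spaces attached to $S^\circ\otimes\Lambda$, which is tame if $\Lambda$ is.
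\end{rmk}

\subsection{Admissible targets}

Now let $\Pi$ be admissible. Fix a level $m$ and put $H=H_m$ and $\fh=\fh_m$.

\begin{lemma}\label{slope}
There is an integer $k$ such that $\RHom_G(\cI(\Lambda),\Pi)=0$ for every lattice $\Lambda$ of level $m$ which is concentrated in degrees $>k$.
\end{lemma}

\begin{proof}
Put $X=\Pi'$, $Y=A_\Lambda'$ and $D_r=D_r(H)$. By Proposition \ref{presentation} and Lemma \ref{abstract} we have to show that $\cU-1$ is bijective on $\Ext^q_{D(H)}(X,Y)$. By Lemma \ref{compact} only the degrees $q\le\dim G$ occur.

The action of $H$ on $Y$ factors through the exponential map to the Banach algebra $\widehat{U(\fh)}[1/p]$, whose unit ball preserves that of $Y$. So there are $r$ and $c$, independent of $\Lambda$, such that $Y$ is a $D_r$-module and $\|\delta y\|\le c\|\delta\|_r\|y\|$.

For a $D(H)$-module $Z$ let $\Phi(Z)=\bigoplus_{u\in H_N/tH_Nt^{-1}}ut\otimes Z$ be the module induced from the twist of $Z$ by $t$, viewed over $H\cap tHt^{-1}$. The functor $\Phi$ is exact and commutes with duality. Let $\psi:Y\to Y$ be the transpose of $t^{-1}$. Consider the $D(H)$-linear maps
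$$\alpha:X\to\Phi(X),\quad x\mapsto\sum_u ut\otimes t^{-1}u^{-1}x,\qquad\quad\beta:\Phi(Y)\to Y,\quad ut\otimes y\mapsto u\psi(y).$$
They are dual to the action map $\Phi(\Pi)\to\Pi$ and to $\cU:A_\Lambda\to\Phi(A_\Lambda)$. Hence $\cU$ acts on Ext-groups by $\xi\mapsto\beta\circ\Phi(\xi)\circ\alpha$.

The action of $D(H)$ on $\Phi(D_r)$ is a continuous homomorphism to a matrix algebra over $D_r$. It extends to $D_s$ for some $s\ge r$. So $\Phi$ takes $D_r$-modules to $D_s$-modules. Let $P_\bullet$ be a resolution of $D_s\otimes X$ by free $D_s$-modules of finite ranks $n_q$. By flatness $D_r\otimes_{D_s}P_\bullet$ resolves $D_r\otimes X$. The map $\alpha$ induces $D_s\otimes X\to\Phi(D_r\otimes X)$, which lifts to a chain map $\alpha_\bullet:P_\bullet\to\Phi(D_r\otimes_{D_s}P_\bullet)$. None of this depends on $\Lambda$.

The complex $\Hom_{D_s}(P_\bullet,Y)=Y^{n_\bullet}$ computes our Ext-groups, and $\cU$ is induced by the chain map $\xi\mapsto\beta\Phi(\xi)\alpha_\bullet$. In degree $q$ this map has the form
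$$(y_j)_j\longmapsto\Big(\sum_{u,j}u\,\psi(\delta_{uij}\,y_j)\Big)_i$$
with fixed elements $\delta_{uij}\in D_r$. If $\Lambda$ is concentrated in degrees $>k$, then $\|\psi\|\le|p|^{k-m}$. For large $k$ the chain map therefore has norm $<1$ in all degrees $q\le\dim G+1$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm} a)]
We show that every lattice $\Lambda$ of level $m$ is good. Put $\fq=\fh\cap\fp$. For a graded $\fq$-module $W$ put $\cV(W)=U(\fh)\otimes_{U(\fq)}W=U(\fh\cap\bn)\otimes W$.

1) The relative standard complex $\cV(\bigwedge^\bullet(\fh/\fq))$ is a graded free resolution of the trivial module, being the Chevalley--Eilenberg resolution for $\fh\cap\bn$. Tensoring with $\Lambda$ gives a finite resolution of $\Lambda$ by the lattices $\cV(\bigwedge^i(\fh/\fq)\otimes\Lambda)$ of level $m$, where $\theta$ acts through $\Lambda$. So it suffices to treat a lattice of the form $\cV(W)$.

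2) As $\fq$ does not increase degrees, $W_{\le j}$ is a $\fq$-submodule of $W$. Let $k$ be as in Lemma \ref{slope}. The lattice $\cV(W_{\le k})$ is tame by Lemma \ref{tameex}, hence good. So it suffices to treat $\cV(W/W_{\le k})$, and we may assume that $W$ is concentrated in degrees $>k$.

3) Now $\RHom_G(\cI(\cV(W)),\Pi)=0$ by Lemma \ref{slope}. The same holds for each $\cV(W_{\le j})$. These lattices are tame, so $\RHom_{(\fg,P)}(\cJ(\cV(W_{\le j})),\Pi)=0$ as well. But $\cJ(\cV(W))$ is the union of the $\cJ(\cV(W_{\le j}))$. Hence $\RHom_{(\fg,P)}(\cJ(\cV(W)),\Pi)=0$, and $\cV(W)$ is good.
\end{proof}

\section{Jacquet functors}

\subsection{Coinvariants}

Put $\cD=D(P)/\fn D(P)=D^\infty(N)\otimes D(L)$. For a solid $\cD$-module $Z$ we have
$$Z_N:=D(L)\otimes_\cD Z=\varinjlim_{N'}e_{N'}Z,$$
where $N'$ runs through the compact open subgroups of $N$, ordered by inclusion. In particular $Z\mapsto Z_N$ is exact. Integration gives $C_c^\infty(N)_N=\delta_P$.

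\begin{lemma}\label{coinv}
For $\sigma\in\Rep^z(L)$ and a bounded complex $Z$ of solid $\cD$-modules, the map $Z\to Z_N$ induces an isomorphism
$$\RHom_\cD(C_c^\infty(N)\otimes\sigma,Z)\cong\RHom_L(\sigma\otimes\delta_P,Z_N).$$
If $\fl$ acts trivially on $\sigma$, the same holds with $D^\infty(P)$ and $D^\infty(L)$ in place of $\cD$ and $D(L)$.
\end{lemma}

\begin{proof}
By adjunction the right hand side is $\RHom_\cD(C_c^\infty(N)\otimes\sigma,Z_N)$. So we have to show that the left hand side vanishes for a module $Z$ with $Z_N=0$. The arguments for $\cJ$ in Lemma \ref{reduction} and Proposition \ref{presentation} use only the action of $P$. Applied to $\sigma$, they reduce us to showing that $\cU-1$ is bijective on
$$\Ext^q_\cD(\ind_{H_P}^P\tau,Z)=\Ext^q_{H_L}(\tau,e_{H_N}Z).$$
Here $\tau$ is an analytic Smith representation of $H_Lt^\Z$ on which $H_N$ acts trivially. Up to a scalar, $\cU^k$ is induced by $t^{-k}$ on $\tau$ and by $e_{H_N}t^k=t^ke_{N_k}$ on $e_{H_N}Z$, where $N_k=t^{-k}H_Nt^k$. The functor $\Ext^q_{H_L}(\tau,-)$ commutes with filtered colimits by Lemma \ref{compact}, and $\varinjlim_ke_{N_k}Z=Z_N=0$. Hence $\cU$ is locally nilpotent. In the smooth variant the functor to be considered is $e_{H_L}\Hom_K(\tau,-)$, and the same argument applies.
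\end{proof}

\subsection{Second adjointness}

\begin{thm}\label{second}
For $\sigma\in\Rep^z(L)$ and $\Pi\in\Rep(G)$ there are natural isomorphisms
$$\RHom_G(\Ind^!_{\bP}(\sigma),\Pi)\cong\RHom_P(C_c^\infty(N)\otimes\sigma,\Pi)\cong\RHom_L(\sigma\otimes\eta,r_P(\Pi))[-d].$$
In particular there is a spectral sequence
$$E_2^{i,j}=\Ext^i_L(\sigma\otimes\delta_P,H^j(\fn,\Pi)_N)\Longrightarrow\Ext^{i+j}_G(\Ind^!_{\bP}(\sigma),\Pi).$$
\end{thm}

\begin{proof}
We have $C_c^\infty(N)\otimes M(\sigma)=D(\fg,P)\otimes_{D(P)}(C_c^\infty(N)\otimes\sigma)$, and $D(\fg,P)$ is free over $D(P)$. So the first isomorphism is Theorem \ref{mainthm} b).

The complex $D(P)\otimes\bigwedge^\bullet\fn$ is a finite free resolution of $\cD$. Hence $Z=\uRHom_{D(P)}(\cD,\Pi)$ is a bounded complex of $\cD$-modules with cohomology $H^j(\fn,\Pi)$. By adjunction and Lemma \ref{coinv}, the middle term of the statement is $\RHom_L(\sigma\otimes\delta_P,Z_N)$. This gives the spectral sequence.

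By Poincar\'e duality for $\fn$, the complex of bimodules $\uRHom_{D(P)}(\cD,D(P))$ is $(\det\fn)^{-1}\otimes\cD[-d]$. Since $\cD$ is perfect over $D(P)$, we get
$$Z=(\det\fn)^{-1}\otimes(\cD\otimes^{\mathbb L}_{D(P)}\Pi)[-d].$$
Therefore $Z_N=(\det\fn)^{-1}\otimes r_P(\Pi)[-d]$.
\end{proof}

The module $H^j(\fn,\Pi)_N$ is the localization of $H^j(\fn,\Pi)^{H_N}$ at the Hecke operator of $t$. Lee's higher Jacquet modules \cite{Le} are the finite slope parts of these spaces of invariants. At the other end, the largest Hausdorff quotient of $H_0(r_P(\Pi))$ is the naive Jacquet module of \cite{Or}.

The next statement completes the proof of Theorem 2.

\begin{cor}\label{identify}
i) For a finite-dimensional algebraic $L$-representation $W$ and a smooth admissible $V$ we have $\Ind^!_{\bP}(W\otimes V)\cong\cF^G_{\bP}(M(W)^\vee,V)$.

ii) Let $\sigma\in\Rep^z(L)$ be of compact type, and suppose that $M(\sigma)\to\Pol(N,\sigma)$ is bijective. Then for every admissible $\Pi$,
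$$\RHom_G(\Ind^G_{\bP}(\sigma),\Pi)\cong\RHom_L(\sigma\otimes\eta,r_P(\Pi))[-d].$$
\end{cor}

\begin{proof}
i) By Theorem \ref{mainthm} b) and c), both sides corepresent the functor $\Hom_{(\fg,P)}(C_c^\infty(N,V)\otimes M(W),-)$ on $\Rep(G)$.

ii) Combine Theorem \ref{mainthm} a) with Theorem \ref{second}.
\end{proof}

\section{Applications}

\subsection{Bernstein--Zelevinsky duality}

Let $C=C^{an}_c(G)$. In $\DBZ=\uRHom_G(-,C)$ the group acts on $C$ by right translation, and the left translations make the result a complex of $D(G)$-modules. A smooth $L$-representation $V$ of finite length has a finite resolution $V_\bullet$ by finitely generated projective smooth representations \cite{Be2}. By definition $\DBZ^\infty(V)=\Hom_L(V_\bullet,C_c^\infty(L))$. We apply $\cF^G_P(M^\vee,-)$ to this complex term by term.

\begin{proof}[Proof of Theorem 3]
All maps below are natural in $C$, hence equivariant for left translation.

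1) We claim that $\underline{\Ext}^q_\fg(M^\vee,C)=0$ for $q>0$. Take a resolution of $M^\vee$ by finite free $U(\fg)$-modules. As $G$ is totally disconnected, the resulting exactness can be checked on germs of functions. The $\fg$-module of germs at a point is $\varinjlim_m\Hom_{O_K}(U(\fh_m),O_K)[1/p]$. Let $M^\circ\subset M^\vee$ be a finitely generated $U(\fh_m)$-submodule which spans $M^\vee$. The $q$-th Ext-group from $M^\vee$ to the $m$-th term of the colimit is $\Ext^q_{O_K}(M^\circ,O_K)[1/p]$. It vanishes for $q>0$, because $M^\circ$ is torsion-free and $O_K$ is complete.

2) Put $Y=\underline{\Hom}_\fg(M^\vee,C)$. It is a $D^\infty(P)$-module. As in Lemma \ref{compact} we have $D^\infty(P)\otimes M^\vee=D(\fg,P)\otimes^{\mathbb L}_{U(\fg)}M^\vee$. Using Remark \ref{internal}, then adjunction with Step 1), and then Lemma \ref{coinv} for $S\otimes V$ with $S$ any Smith space, we obtain
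\begin{align*}
\DBZ(\cF^G_{\bP}(M,V))&=\uRHom_{(\fg,P)}(M^\vee\otimes C_c^\infty(N,V),C)\\
&=\uRHom_{D^\infty(P)}(C_c^\infty(N,V),Y)\\
&=\uRHom_{D^\infty(L)}(V\otimes\delta_P,Y_N).
\end{align*}

3) Put $R=C^\infty(G/P)$ and $\cF=\cF^G_P(M^\vee,{\bf 1})$. Let $i^G_P$ denote smooth induction. For smooth $V_1$ of countable dimension, multiplication of functions gives isomorphisms
$$C_c^\infty(G)\otimes_R\cF\cong Y,\qquad i^G_P(V_1)\otimes_R\cF\cong\cF^G_P(M^\vee,V_1),$$
as one sees on germs. After choosing a section of $G\to G/P$, the left hand sides become $C_c^\infty(P)\otimes\cF$ and $V_1\otimes\cF$. The map sending $\phi$ to $(g,l)\mapsto\int_N\phi(glu)\,du$ is an $R$-linear isomorphism $C_c^\infty(G)_N\cong\delta_P\otimes i^G_P(C_c^\infty(L))$. Hence
$$Y_N\cong\delta_P\otimes\cF^G_P(M^\vee,C_c^\infty(L)).$$
Here the functor uses left translation on $C_c^\infty(L)$, and the remaining action of $L$ is by right translation.

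4) The terms of $V_\bullet$ are direct summands of finite sums of modules $D^\infty(L)e_{L'}$. So they are projective as solid $D^\infty(L)$-modules, and the last line of Step 2) equals $\cF^G_P(M^\vee,\Hom_L(V_\bullet,C_c^\infty(L)))$.
\end{proof}

For $P=G$ the first and third equalities of Step 2) are trivial, so the theorem holds in that case too.

\subsection{Emerton's adjunction formula}\label{emerton}

Let $F=\Q_p$, and let $\sigma$ and $\Pi$ be admissible. Emerton's Jacquet module is an essentially admissible $L$-representation with
$$\Hom_L(\sigma\otimes\delta_P,J_P(\Pi))=\Hom_P(C_c^\infty(N)\otimes\sigma,\Pi),$$
see \cite[Thm.~0.3 and 0.5]{Em1}. The right hand side equals $\Hom_{(\fg,P)}(C_c^\infty(N)\otimes M(\sigma),\Pi)$. Let $\cM_\sigma$ be the image of $M(\sigma)$ in $\Pol(N,\sigma)$. A map is {\it balanced} if it factors through $C_c^\infty(N)\otimes\cM_\sigma$. The representation $I^G_{\bP}(\sigma)$ is the closed subrepresentation of $\Ind^G_{\bP}(\sigma)$ generated by $C_c^\infty(N)\otimes\sigma$.

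\begin{proof}[Proof of Theorem 4]
In each degree $M(\sigma)\to\Pol(N,\sigma)$ is a morphism of admissible $L$-representations, so it is strict with closed image. Intersecting the lattices of Example \ref{exind} with $\cM_\sigma$ gives a growth condition for which $\cI(\cM_\sigma)$ is closed in $\Ind^G_{\bP}(\sigma)$. Since $M_\Lambda$ is dense in $A_\Lambda$, the translates of $\cJ(\cM_\sigma)$ span a dense subspace of $\cI(\cM_\sigma)$. Hence $\cI(\cM_\sigma)=I^G_{\bP}(\sigma)$, and the formula is Theorem \ref{mainthm} a) in degree zero.

Now let $P=B$ and $J_B(\Pi)\ne0$. Enlarge $K$ so that it splits the group and so that $J_B(\Pi)$ contains a character. We get a non-zero $(\fg,B)$-map $C_c^\infty(N)\otimes M(\chi)\to\Pi$ for some character $\chi$. The Verma module $M(\chi)$ has a composition series by $(\fg,B)$-submodules whose simple factors are of the form $\cM_{\chi'}$. The first step on which the map does not vanish gives a non-zero map $C_c^\infty(N)\otimes\cM_{\chi'}\to\Pi$. It extends to $I^G_{\bar B}(\chi')\to\Pi$. This is a non-zero morphism of admissible representations with irreducible target, so it is surjective.
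\end{proof}

\subsection{Liouville weights}

Strauch and Wu point out in \cite[Rem.~1.11]{SW} that weights which are very well approximated by integers may cause difficulties. The following example shows that the case distinction in Theorem \ref{mainthm} is necessary.

\begin{exam}\label{liouville}
Let $G={\rm SL}_2(\Q_p)$. Let $\chi$ be a character of the torus of weight $\lambda\in\Z_p\setminus\Z$ with $\liminf_{n\to\infty}|\lambda-n|^{1/n}=0$. In the standard bases the map $M(\chi)\to\Pol(N,\chi)$ is diagonal, with entries $n!\,\lambda(\lambda-1)\cdots(\lambda-n+1)$. So it is bijective. But the inverses of these entries do not have exponential growth. Hence $M(\chi)^\dagger\to\Pol(N,\chi)^\dagger$ is not surjective, and neither is
$$j:\Ind^!_{\bar B}(\chi)\longrightarrow\Ind^G_{\bar B}(\chi).$$

Suppose that the inclusion of $C_c^{\rm lp}(N,\chi)$ into $\Pi=\Ind^!_{\bar B}(\chi)$ extended to a $G$-map $s$ on $\Ind^G_{\bar B}(\chi)$. Then $js$ would be the identity on $C_c^{\rm lp}(N,\chi)$, hence everywhere, which is impossible. So the map of Theorem 1 b) is not surjective for this $\Pi$, already in degree zero. In particular $\Ind^!_{\bar B}(\chi)$ is not admissible. Nevertheless, by Theorem \ref{mainthm} a), the map $j$ induces a bijection on all Ext-groups into every admissible representation.
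\end{exam}

\end{document}
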